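\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\p{\partial}
\newcommand\ep{\epsilon}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}

\begin{document}

\title{Convergence to minimal traveling waves in epidemic, combustion, and
predator-prey systems of Fisher-KPP type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
This paper deals with the large time behavior of two-component
reaction-diffusion systems of Fisher-KPP type which have no comparison
principle. We first show that the traveling wave of minimal speed is unique and
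stable. We then show that, in every space dimension $N$, every solution
generated by a localized invasion converges to this wave uniformly on $\RR^N$.
In the direction $\omega$, the front is located at
$ct-\frac{N+2}{c}\ln t+s(\omega)$, where $s$ is continuous. The result covers
the diffusive Kermack-McKendrick model whenever the susceptibles diffuse less
than four times as fast as the infectives, and the thermo-diffusive system with
KPP kinetics for every Lewis number larger than $1/4$. With equal diffusivities,
it also covers the endemic model and the Lotka-Volterra predator-prey model for
all kinetic parameters which permit invasion. No smallness, symmetry, or
spectral condition is imposed. The proof follows Shen's part metric approach to
scalar equations, with the part metric replaced by a weighted relative entropy.

\section{Introduction}

We consider the system
\begin{equation}\label{main-eq}
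\begin{cases}
u_t=\Delta u+u(v-\gamma),\\
v_t=D\Delta v+(\mu+\rho v)(1-v)-uv,
\end{cases}
\qquad t>0,\ x\in\RR^N,
\end{equation}
where $N\ge1$, $D>0$, $0\le\gamma<1$, and $\mu,\rho\ge0$. We put
$$
r=1-\gamma,\qquad \lambda=\sqrt r,\qquad c=2\lambda .
$$
The initial data are subject to the following standing assumption.

\medskip
\noindent{\bf (H0)} {\it $u_0$ and $v_0$ are continuous, $u_0\ge0$,
$u_0\not\equiv0$, $0\le v_0\le1$, and $u_0$ and $1-v_0$ have compact support.}
\medskip

System \eqref{main-eq} describes a consumer $u$ which invades a region occupied
by a resource $v$. It contains several classical models. When
$\mu=\rho=0<\gamma$, it is the diffusive Kermack-McKendrick model, in which $u$
and $v$ are the densities of infectives and susceptibles. Noble \cite{Nob} used
it to describe the spread of the Black Death. When $\mu=\rho=\gamma=0$, it is
the thermo-diffusive system with KPP kinetics and Lewis number $1/D$, which also
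describes quadratic autocatalysis. When $\gamma>0$, the case $\rho=0<\mu$ is the
endemic model with births and deaths, and the case $\mu=0<\rho$ is the
Lotka-Volterra predator-prey model with logistic prey.

If $\mu=\rho=\gamma=0$, $D=1$, and $u_0+v_0\equiv1$, then \eqref{main-eq}
reduces to the Fisher-KPP equation
\begin{equation}\label{kpp-eq}
u_t=\Delta u+u(1-u).
\end{equation}
For $N=1$, convergence to the wave of minimal speed goes back to Kolmogorov,
Petrovsky and Piskunov \cite{KPP}, and Bramson \cite{Bra} found the position of
the front up to $o(1)$. PDE proofs are given in \cite{HNRR,NRR}. For $N\ge2$,
G\"artner \cite{Gar} located the front up to $O(1)$, and convergence to the wave
was proved by Ducrot \cite{Du1} and, with a convergent shift, by Roquejoffre,
Rossi and Roussier-Michon \cite{RRR}. All these works use the comparison
principle for \eqref{kpp-eq}.

System \eqref{main-eq} has no comparison principle, since $v$ promotes $u$ while
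$u$ depletes $v$. Its traveling waves have long been known, see
\cite{BiNe,Dun,HoIl,Mar}. It has been an open problem whether they describe the
solutions with localized initial data. For the Cauchy problem, Chen and Qi
\cite{ChQi} estimated the position of the front in quadratic autocatalysis,
Ducrot \cite{Du2} obtained the logarithmic delay in the Kermack-McKendrick case,
and Ducrot, Giletti and Matano \cite{DGM} determined spreading speeds in
predator-prey systems. These results do not identify the profile of the front.
Convergence of the profile was proved by Ducrot and Giletti \cite{DuGi} for
immobile susceptibles, where an integration in time gives a scalar equation.

There are also stability results for data which are adapted to a wave. Local
stability for nearly equal diffusivities is studied in \cite{FoGa,LiWu}. Avery
and Scheel \cite{AvSc} and Avery \cite{Ave} proved, in one dimension and under
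spectral assumptions, that pulled fronts attract certain open sets of steep
data. Guo and Shimojo \cite{GuSh} proved convergence in systems with equal
diffusivities when the initial relative entropy with respect to the wave is
integrable against an exponential weight. Under (H0) that integral is infinite
at all times, and the solution falls behind every fixed translate of the wave.

We solve the problem under any one of the following assumptions.

\medskip
\noindent{\bf (H1)} {\it $\mu=\rho=0$ and $0<D<4$.}

\smallskip
\noindent{\bf (H2)} {\it $\gamma>0$, $\mu+\rho>0$, and $\rho-\mu<(2-D)r$.}

\smallskip
\noindent{\bf (H3)} {\it $\gamma>0$, $\mu=0$, $\rho\ge r$, and $D=1$.}
\medskip

\noindent For $D=1$, they cover each of the four models above for all values of
its kinetic parameters. We prove that

\medskip
\noindent$\bullet$ {\it The traveling wave of speed $c$ is unique up to
translation} (see Theorem \ref{wave-thm}).

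\medskip
\noindent$\bullet$ {\it Every solution satisfying (H0) converges to this wave
uniformly in space, with the delay $\frac{N+2}{c}\ln t$ and a limiting shift
which is continuous in the direction} (see Theorem \ref{main-thm}).

\medskip
\noindent$\bullet$ {\it In the Kermack-McKendrick model, the density of
susceptibles who escape the epidemic converges to a constant which depends
neither on the initial data nor on the dimension} (see Remark \ref{main-rk}(1)).
\medskip

To the best of our knowledge, the last two statements are new even for the
Kermack-McKendrick model with $N=D=1$.

Our approach comes from Shen's work \cite{She} on the stability of transition
waves of scalar Fisher-KPP equations. There the distance between a solution $u$
and a wave $U$ is the part metric $\sup|\ln(u/U)|$, which does not increase in
time. Two-term bounds at the leading edge keep $u/U$ close to $1$ ahead of the
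front, and the distance is then forced to decay. For \eqref{main-eq} the proof
of monotonicity of the part metric breaks down, so we measure the ratios $u/U$
and $v/V$ by an integral of Volterra's function $p-1-\ln p$. This is the entropy
used in \cite{GuSh}. To carry out Shen's scheme with it, we construct a weight
which allows unequal diffusivities and makes the entropy decay like a power of
time. We then prove two-term bounds at the leading edge which show that, at a
large time $t$, the entropy density relative to the correctly placed wave is
bounded near the front by a power of $\ln t$. A further time $t^{1/3}$ makes the
entropy small, and during that time the logarithmic delay hardly changes. The
idea of approximating the leading edge by a Dirichlet problem and matching it
with the wave is taken from \cite{Gar,HNRR,NRR}.

Section 2 contains the notations and the main results. Minimal waves are
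constructed in section 3, and their stability and uniqueness are proved in
section 4. Section 5 treats the leading edge of a general solution, and section
6 completes the proofs.

\section{Notations, definitions, and main results}

From now on, (H0) and one of (H1), (H2), (H3) are in force. Let $\Gamma_t$ be
the kernel of $e^{t\Delta}$. By standard parabolic theory, \eqref{main-eq} has a
unique classical solution $(u,v)$ with initial value $(u_0,v_0)$ which is
bounded on bounded time intervals, and
\begin{equation}\label{basic-eq}
0<u(t,\cdot)\le e^{rt}e^{t\Delta}u_0,\qquad 0<v(t,\cdot)\le1\qquad(t>0).
\end{equation}
The letters $C$ and $\delta$ denote positive constants which may change from
line to line. They may depend on the parameters, the wave, and the initial data,
but not on time, position, or direction. We write $a^\pm=\max\{\pm a,0\}$.

Each of (H1)--(H3) implies $r+\mu-Dr/4>0$. We can therefore fix $\kappa$ such
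that
\begin{equation}\label{kappa-eq}
\lambda/2<\kappa<\lambda,\qquad \delta_0:=c\kappa+\mu-D\kappa^2>0 .
\end{equation}

\begin{definition}
A {\rm minimal wave} is a solution $(U,V)$ on $\RR$ of
\begin{equation}\label{wave-eq}
U''+cU'+U(V-\gamma)=0,\qquad DV''+cV'+(\mu+\rho V)(1-V)-UV=0
\end{equation}
such that $U$ is positive and bounded, $0<V\le1$, and $(U,V)(+\infty)=(0,1)$. It
is called {\rm normalized} if $e^{\lambda z}U(z)=z+O(1)$ as $z\to+\infty$.
\end{definition}

\begin{theorem}\label{wave-thm}
There is exactly one normalized minimal wave $(U,V)$, and every minimal wave is
a translate of it. The limit $(U_-,V_-)=(U,V)(-\infty)$ exists and is given as
follows.
\begin{itemize}
\item[(1)] Under (H1) with $\gamma>0$, $U_-=0$ and $0<V_-<\gamma$.
\item[(2)] Under (H1) with $\gamma=0$, $(U_-,V_-)=(1,0)$.
\item[(3)] Under (H2) or (H3), $(U_-,V_-)=(u^*,\gamma)$, where
$u^*=(\mu+\rho\gamma)r/\gamma$.
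\end{itemize}
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main-thm}
Let $(U,V)$ be the normalized minimal wave. There is a continuous function
$s:\mathbb S^{N-1}\to\RR$, depending on $(u_0,v_0)$, such that, with
$$
X(t,\omega)=ct-\frac{N+2}{c}\ln t+s(\omega),
$$
we have
$$
\lim_{t\to\infty}\ \sup_{R\ge0,\ \omega\in\mathbb S^{N-1}}
\Big(\big|u(t,R\omega)-U(R-X(t,\omega))\big|
+\big|v(t,R\omega)-V(R-X(t,\omega))\big|\Big)=0 .
$$
The shift is determined by
\begin{equation}\label{shift-eq}
e^{\lambda s(\omega)}=(4\pi)^{-N/2}\lim_{t\to\infty}
\int_{\RR^N}(x\cdot\omega-ct)\,e^{\lambda(x\cdot\omega-ct)}u(t,x)\,dx .
\end{equation}
\end{theorem}

\begin{remark}\label{main-rk}
\begin{itemize}
\item[(1)] By Theorem \ref{main-thm}, $(u,v)\to(U_-,V_-)$ uniformly on
$|x|\le c't$ for every $c'<c$. Since \eqref{wave-eq} does not involve $N$, the
final density $V_-$ in the Kermack-McKendrick model depends on $\gamma$ and $D$
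only.
\item[(2)] Many cases of Theorem \ref{wave-thm} are known from ODE arguments,
see \cite{BiNe,Dun,HoIl,Mar}. We give a full proof because we need the estimates
in it, and because uniqueness follows at once from our stability estimate.
\item[(3)] We do not prove convergence outside (H1)--(H3). In particular, the
case $\mu=\rho=0$, $D\ge4$ remains open. The number $4$ is a natural limit of
the method. When $\mu=\rho=0$, $1-V$ decays no faster than $e^{-cz/D}$, so
$e^{\lambda z}(1-V)^2$ is not integrable at $+\infty$ if $D\ge4$.
\end{itemize}
\end{remark}

\section{Minimal waves}

This section establishes the existence of minimal waves and the estimates on
them which are used later. We write $W=1-V$. With $w=e^{\lambda z}U$, the first
equation in \eqref{wave-eq} becomes $w''=Ww$.

We start with two elementary facts. First, Gronwall's inequality applied to
$w/(1+z)$ gives
\begin{equation}\label{gronwall-eq}
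w\ge0,\quad w''\le C_1e^{-\kappa z}w\ \text{ on }[0,\infty)
\quad\Longrightarrow\quad w\le C\big(w(0)+|w'(0)|\big)(1+z),
\end{equation}
where $C$ depends only on $C_1$ and $\kappa$. The same holds on intervals
$[0,n]$. Second, if $h\ge0$ is bounded and $h_t\ge d\Delta h-Mh$ on
$[t-1,t]\times\RR^N$, then comparison with the heat equation gives
\begin{equation}\label{lower-eq}
h(t,x)\ge C^{-1}e^{-M-C|x-x_0|^2}\inf_{B_1(x_0)}h(t-1,\cdot)
\qquad(x,x_0\in\RR^N),
\end{equation}
where $C$ depends only on $d$ and $N$.

\begin{proposition}\label{existence-prop}
A minimal wave exists.
\end{proposition}

\begin{proof}
For $n\ge1$, let $\mathcal K_n$ be the set of $W\in C([-n,n])$ with
$0\le W\le\min\{1,e^{-\kappa z}\}$. Given $W\in\mathcal K_n$, let $w>0$ solve
$w''=Ww$, $w'(-n)=0$, $w(0)=1$. Since $(w'/w)'=W-(w'/w)^2$, we have
$0\le w'\le w$. By \eqref{gronwall-eq}, there is $\ep>0$, independent of $n$ and
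$W$, such that $U=\ep e^{-\lambda z}w$ satisfies
\begin{equation}\label{approx-eq}
U\le\delta_0e^{-\kappa z}\quad(z\ge0),\qquad
U\le\ep e^{-\lambda z}\quad(z\le0).
\end{equation}
Let $\hat W$ solve
$$
-D\hat W''-c\hat W'+\big(U+\mu+\rho(1-W)\big)\hat W=U,\qquad \hat W(\pm n)=0 .
$$
The maximum principle gives $0\le\hat W\le1$. By \eqref{kappa-eq} and
\eqref{approx-eq}, $e^{-\kappa z}$ is a super-solution on $[0,n]$. Hence
$W\mapsto\hat W$ is a continuous compact map of $\mathcal K_n$ into itself, and
it has a fixed point by Schauder's theorem. For this fixed point, $(U,1-W)$
solves \eqref{wave-eq} on $(-n,n)$.

Letting $n\to\infty$ along a subsequence, we obtain a solution of
\eqref{wave-eq} on $\RR$ which satisfies $U>0$, \eqref{approx-eq}, and
$0\le1-V\le\min\{1,e^{-\kappa z}\}$. The strong maximum principle gives $V>0$.

It remains to bound $U$ on $(-\infty,0]$. Testing the equation for $V$ against
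cut-off functions, we find $\sup_z\int_z^{z+1}UV<\infty$, and also
$\int_\RR UV<\infty$ if $\mu=\rho=0$. The function
$$
G(z)=\tfrac12e^{-\lambda z-|z|}
$$
is a fundamental solution of $-\p_z^2-c\p_z+\gamma$. It is bounded, and it
decays exponentially at both ends if $\gamma>0$. Since $\gamma=0$ occurs only
under (H1), $G*(UV)$ is bounded in all cases. We have
$U-G*(UV)=A_1e^{-(1+\lambda)z}+A_2e^{(1-\lambda)z}$ for some constants
$A_1,A_2$, and \eqref{approx-eq} forces $A_1=0$. Hence $U$ is bounded.
\end{proof}

\begin{proposition}\label{property-prop}
Let $(U,V)$ be any minimal wave.
\begin{itemize}
\item[(1)] Exactly one translate of $(U,V)$ is normalized. Moreover,
$W\le Ce^{-\kappa z}$ and $|\ln U|+|\ln V|\le C(1+z^2)$ on $\RR$.
\item[(2)] Under (H1), $0<V'\le\frac cDW$, and Theorem \ref{wave-thm}(1),(2)
hold for $(U,V)$.
\item[(3)] Under (H3), $\rho W-U\le r^2$.
\end{itemize}
\end{proposition}

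\begin{proof}
(1) The function $w=e^{\lambda z}U$ is positive and convex, and $w(-\infty)=0$.
Hence $w'>0$. From $(w'/w)'=W-(w'/w)^2$ and $W(+\infty)=0$, we get $w'/w\to0$ at
$+\infty$, so $U\le Ce^{-\kappa z}$. Since $-DW''-cW'+\mu W\le U$, the maximum
principle on $[0,\infty)$ and \eqref{kappa-eq} give $W\le Ce^{-\kappa z}$. By
\eqref{gronwall-eq}, $w''$ decays exponentially at $+\infty$. Thus
$w=A_0z+O(1)$ with $A_0>0$, and a unique translation makes $A_0=1$. The bounds
on the logarithms follow from \eqref{lower-eq} applied to $U(x-ct)$ and
$V(x-ct)$.

(2) By the equation, $V'$ and $V''$ are bounded. Since $(e^{cz/D}V')'>0$ and
$e^{cz/D}V'\to0$ at $-\infty$, we have $V'>0$. Hence $V_-<1$ exists and
$V'(\pm\infty)=0$. Integrating $(DV'+cV)'=UV$, we obtain
$$
DV'\le cW,\qquad \int_\RR UV=c(1-V_-),\qquad
c\big(V(z)-V_-\big)\le\int_{-\infty}^zUV .
$$
Also $U=G*(UV)$, because the difference is a bounded solution of the homogeneous
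equation which vanishes at $+\infty$.

If $\gamma>0$, it follows that $U_-=0$ and $\gamma\int U=\int UV>V_-\int U$, so
$V_-<\gamma$. For $z$ with $\int_{-\infty}^zU\le c/2$, the last inequality in
the display gives $V_-\ge V(z)/2>0$. If $\gamma=0$, then $c=2$ and
$G(-\infty)=\frac12$, so $U_-=1-V_->0$. The integrability of $UV$ then forces
$V_-=0$.

(3) Let $\cL=-\p_z^2-c\p_z$, $g=\rho W-U$, and $Y=-g-rW$. We have
$\cL U=U(V-\gamma)$ and $\cL V=Vg$. It follows that
$$
\cL Y+(\gamma W+\rho V)Y=-(\rho+r)\gamma W^2,\qquad
\cL g=-\big(\gamma W+(\rho-r)V\big)g-\rho W(V-\gamma).
$$
Since $Y$ is bounded and $\gamma W+\rho V\ge\min\{\gamma,\rho\}>0$, the maximum
principle gives $Y\le0$, that is, $g\ge-rW$.

Let $\Pi(v)=\int_v^\gamma(1-a)(\gamma-a)a^{-1}da$ for $0<v\le\gamma$, and
$\Pi(v)=0$ for $v\ge\gamma$. This function is convex and locally $C^{1,1}$. Put
$\Phi=\frac12g^2+\rho\Pi(V)$. Since $\rho\ge r$, we have almost everywhere
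$$
\cL\Phi\le g\,\cL g+\rho\Pi'(V)\,\cL V\le-\rho\,g\,W\,(V-\gamma)^+ .
$$
If $\Phi>r^4/2$ and $V\ge\gamma$, then $|g|>r^2$ and $g\ge-rW\ge-r^2$, so $g>0$.
Hence $\cL\Phi\le0$ wherever $\Phi>r^4/2$. Therefore $Z=(\Phi-r^4/2)^+$
satisfies $(e^{cz}Z')'\ge0$ in the sense of distributions.

The function $Z$ vanishes near $+\infty$. If $Z\not\equiv0$, then $Z'<0$
somewhere, and so $Z\ge\delta e^{c|z|}$ near $-\infty$. This is impossible,
because $\Phi\le C(1+z^2)$ by (1). Thus $Z\equiv0$ and $|g|\le r^2$.
\end{proof}

\section{Stability and uniqueness of minimal waves}

Here we introduce the substitute for the part metric and prove that it decays.
Fix a normalized minimal wave $(U,V)$. Write $y=(z,y')\in\RR\times\RR^{N-1}$ and
consider \eqref{main-eq} in the moving frame,
\begin{equation}\label{moving-eq}
u_t=\Delta u+cu_z+u(v-\gamma),\qquad
v_t=D\Delta v+cv_z+(\mu+\rho v)(1-v)-uv .
\end{equation}
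In this section only, $(u,v)$ denotes an arbitrary positive solution of
\eqref{moving-eq}. Let
$$
H(p)=p-1-\ln p,\qquad p=\frac uU,\quad q=\frac vV,\qquad
E_1=UH(p),\quad E_2=VH(q).
$$
We will use the elementary inequalities
\begin{equation}\label{H-eq}
H(p)\ge(\sqrt p-1)^2,\qquad (p-1)^2\le2\max\{1,p\}H(p).
\end{equation}

\begin{lemma}\label{entropy-lem}
With $A=\rho W-U-\mu$, we have
\begin{align*}
(\p_t-\Delta-c\p_z)E_1&=(V-\gamma)E_1+(u-U)(v-V)-U|\nabla\ln p|^2,\\
(\p_t-D\Delta-c\p_z)E_2&\le AE_2-(u-U)(v-V)-\rho(v-V)^2-DV|\nabla\ln q|^2 .
\end{align*}
The same holds when $(U,V)$ is replaced by a positive constant solution.
\end{lemma}

\begin{proof}
As a function of $(v,V)$, $E_2$ has gradient $(1-1/q,-\ln q)$, and its Hessian
evaluated on $(\nabla v,\nabla V)$ is $V|\nabla\ln q|^2$. The reaction terms for
$v$ and $V$ are $\mu+av$ and $\mu+AV$, where $a-A=-\rho(v-V)-(u-U)$. Their
contribution is
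$$
\mu\big(1-1/q-\ln q\big)+(a-A)(v-V)+AE_2,
$$
and the first term is nonpositive. This gives the second formula. The
computation for $E_1$ is the same, with $0$, $v-\gamma$, $V-\gamma$ in place of
$\mu$, $a$, $A$.
\end{proof}

The terms $\pm(u-U)(v-V)$ cancel if $E_1$ and $E_2$ are given the same weight.
We choose
$$
\psi(z)=\exp\int_0^zk,\qquad
k=\begin{cases}\dfrac{4\lambda}{4+DW}&\text{under (H1)},\\[2mm]
\lambda&\text{under (H2) or (H3)},\end{cases}
\qquad \cE=\psi\,(E_1+E_2).
$$
Since $\lambda/2\le k\le\lambda$ and $\lambda-k\le W\le Ce^{-\kappa z}$,
\begin{equation}\label{psi-eq}
C^{-1}e^{\lambda z}\le\psi\le e^{\lambda z}\quad(z\ge0),\qquad
e^{\lambda z}\le\psi\le e^{\lambda z/2}\quad(z\le0).
\end{equation}

\begin{proposition}[Stability]\label{stability-prop}
Let $m=(N+4)^2$ and $T\ge2$. Let $(u,v)$ be a positive classical solution of
\eqref{moving-eq} on $[0,T]\times\RR^N$ such that $v\le1$ and
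$(1+|y|)^{-3}\cE$ is bounded. Assume that, for some $\Lambda>0$,
\begin{equation}\label{initial-eq}
\cE(0,y)\le\frac{\Lambda}{1+|z|}\Big(1+\frac{|y|^2}{T}\Big)^{12}
\qquad(y\in\RR^N).
\end{equation}
Then, with $C$ independent of $T$, $\Lambda$, and $(u,v)$,
$$
\int_{\RR^N}(1+|y|^2)^{-m}\cE(T,y)\,dy\le C\Lambda\,T^{-1/4}\ln T .
$$
\end{proposition}

\begin{proof}
The proof has three steps.

\smallskip
\noindent{\bf Step 1.} We construct a slowly varying test function. Let
$\tau_0\ge1$ be a large constant, to be fixed in Step 2, and put
$$
\tau=\tau_0+T-t,\qquad
\chi=\tau^{\frac14-\frac N2}\Big(1+\frac{|y|^2}{4m\tau}\Big)^{-m},\qquad
\sigma=\frac{|y|^2}{4m\tau+|y|^2}.
$$
Differentiation gives
$|\chi_t|+|\nabla\chi|+|\Delta\chi|\le C\tau_0^{-1/2}\chi$ and
\begin{equation}\label{chi-eq}
\tau\,\frac{\chi_t+\Delta\chi}{\chi}
=-\frac14+\frac{N+2}{2}\sigma-(m+1)\sigma^2
\le-\frac14+\frac{(N+2)^2}{16(m+1)}\le0 .
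\end{equation}
Let $\Psi=\psi\chi$. By Lemma \ref{entropy-lem} and integration by parts,
\begin{equation}\label{balance-eq}
\frac d{dt}\int\chi\cE\le\int\Psi\,(B_1E_1+B_2E_2)-D\int\Psi V(\p_z\ln q)^2,
\end{equation}
where
\begin{align*}
B_1&=\frac{\chi_t+\Delta\chi}{\chi}+2(k-\lambda)\frac{\chi_z}{\chi}
+k'+(k-\lambda)^2-W,\\
B_2&=D(k'+k^2)-ck+A+O(\tau_0^{-1/2}).
\end{align*}
To justify the integrations by parts here and in Step 2, one first multiplies
$\chi$ by a nonnegative cut-off function $\zeta(y/R)$. The additional terms are
bounded by $CR^{-1}\int\chi\cE$. By the growth assumption on $\cE$, they
disappear from the final time-integrated inequality as $R\to\infty$.

\smallskip
\noindent{\bf Step 2.} We show that the right side of \eqref{balance-eq} is
nonpositive if $\tau_0$ is large.

Under (H2) or (H3) we have $k=\lambda$. Then $B_1\le0$ by \eqref{chi-eq}, and
$B_2=(D-2)r+A+O(\tau_0^{-1/2})$. Under (H2), $A\le\rho-\mu<(2-D)r$. Under (H3),
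$A\le r^2<r=(2-D)r$ by Proposition \ref{property-prop}(3). Hence $B_2\le0$ for
large $\tau_0$.

Now assume (H1). Then $k'=kDV'/(4+DW)$. Using $DV'\le cW$, $\lambda\le1$, and
$D<4$, we get
$$
k'+(k-\lambda)^2\le\frac{(8+D^2W)W}{(4+DW)^2}\le\frac W2 .
$$
Since $|k-\lambda|\le W$, it follows that
$B_1\le(-\frac12+C\tau_0^{-1/2})W\le0$.

To control $B_2$ we use the last term in \eqref{balance-eq}. Let $\beta=Vk/2$.
Since $\p_zH(q)=(q-1)\p_z\ln q$, completing the square gives
$$
-(\p_z\ln q)^2\le2\beta\,\p_zH(q)+\beta^2(q-1)^2 .
$$
From $v\le1$ we have $\max\{1,q\}\le1/V$, so $(q-1)^2\le2H(q)/V$ by
\eqref{H-eq}. Multiplying by $D\Psi V$ and integrating by parts, we obtain
$$
-D\int\Psi V(\p_z\ln q)^2\le
-D\int\Psi E_2\Big(\frac{Vk^2}{2}+2kV'+Vk'+Vk\frac{\chi_z}{\chi}\Big).
$$
The total coefficient of $\Psi E_2$ is therefore at most
$$
k\Big(\frac{Dk(1+W)}{2}-c\Big)+D(Wk'-2kV')-U+C\tau_0^{-1/2}.
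$$
The first term equals $-(4-D)k^2/2$, which is at most $-(4-D)r/8$. The second
term is nonpositive, because $V'>0$ and $Wk'\le kV'$. Hence the coefficient is
negative for large $\tau_0$.

\smallskip
\noindent{\bf Step 3.} With $\tau_0$ now fixed, Step 2 and \eqref{initial-eq}
give
$$
\int\chi\cE\,\Big|_{t=T}\le\int\chi\cE\,\Big|_{t=0}
\le C\Lambda T^{\frac14-\frac N2}\int\frac{(1+|y|^2/T)^{12-m}}{1+|z|}\,dy
\le C\Lambda T^{\frac14-\frac N2}\,T^{\frac{N-1}2}\ln T .
$$
Since $\chi(T,y)\ge C^{-1}(1+|y|^2)^{-m}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wave-thm}, except for (3)]
By Propositions \ref{existence-prop} and \ref{property-prop}, only uniqueness
remains. Let $(\tilde U,\tilde V)$ be another normalized minimal wave, regarded
as a stationary solution of \eqref{moving-eq}. As $z\to+\infty$, we have
$\tilde U/U=1+O(1/z)$ and $\tilde V/V=1+O(e^{-\kappa z})$. Hence
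$\psi E_1=O(1/z)$ and $\psi E_2=O(e^{(\lambda-2\kappa)z})$. For $z\le0$,
Proposition \ref{property-prop}(1) and \eqref{psi-eq} give
$\cE\le C(1+z^2)e^{\lambda z/2}$. Thus \eqref{initial-eq} holds with $\Lambda$
independent of $T$. Letting $T\to\infty$ in Proposition \ref{stability-prop}, we
get $\cE\equiv0$.
\end{proof}

\section{The leading edge of solutions}

We return to the solution of \eqref{main-eq} with initial value $(u_0,v_0)$ and
derive two-term bounds ahead of its front. Put
$$
b=\frac{N+2}2,\qquad L=L(t)=\ln^2(t+3),\qquad
\zeta_R(x)=R^{-N}e^{-\sqrt{1+|x|^2/R^2}} .
$$
Note that $|\nabla\zeta_R|\le R^{-1}\zeta_R$ and
$|\Delta\zeta_R|\le CR^{-2}\zeta_R$, and that $e^{-\delta L}$ decays faster than
every power of $t$.

Behind the front we need only the following rough bound. It is proved by local
integral estimates in the spirit of \cite{CoXi}.

\begin{lemma}\label{bound-lem}
We have $u(t,x)\le C\ln(2+t)$. If $\gamma>0$, then $u$ is bounded.
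\end{lemma}

\begin{proof}
By \eqref{basic-eq}, we may assume $t\ge1$. From
$u(t)\le e^re^{\Delta}u(t-1)$ and Duhamel's formula for $u(t-1)$, we get
$$
u(t,x)\le C+C\int_0^{t-1}e^{-\gamma(t-s)}\int\Gamma_{t-s}(x-y)(uv)(s,y)\,dy\,ds .
$$
If $R^2\le t-s\le4R^2$, then $\Gamma_{t-s}\le C\zeta_R$. Test the equation for
$v$ against $\zeta_R(x-\cdot)$ and use $0\le v\le1$. This shows that the
integral of $\zeta_R(x-\cdot)uv$ over these times is at most
$C(1+(\mu+\rho)R^2)$. Hence
$$
u(t,x)\le C+C\sum_{j\ge0,\ 4^j\le t}e^{-\gamma4^j}\big(1+(\mu+\rho)4^j\big).
$$
The sum is bounded if $\gamma>0$. If $\gamma=0$, then $\mu=\rho=0$ and the sum
is $O(\ln(2+t))$.
\end{proof}

\begin{proposition}\label{edge-prop}
The limit in \eqref{shift-eq} exists, is positive, and is continuous in
$\omega$. Define $s(\omega)$ and $X(t,\omega)$ accordingly. Write
$x=X(t,\omega)\omega+y$ and $z=y\cdot\omega$. For all large $t$ and all
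$\omega$, the following estimates hold at $(t,x)$.
\begin{itemize}
\item[(1)] $|e^{\lambda z}u-z^+|\le CL^4$ if $|y|\le t^{1/5}$.
\item[(2)] $e^{\lambda z}u\le CL^2(1+|z|)$ and $1-v\le CL^2e^{-\kappa z}$ for
all $y$.
\item[(3)] $(\ln v)^-\le C(L+|z|)^2$ and $(\ln u)^-\le C(L^4+|y|)^2$ for all
$y$. Moreover, $(\ln u)^-\le C(L^4+|z|)^2$ if $|y|\le\frac12t^{1/5}$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose coordinates in which $\omega=(1,0,\dots,0)$. All constants below are
independent of $\omega$. Let $\xi=x-ct\omega$, regard $u$ and $v$ as functions
of $(t,\xi)$, and put $w=e^{\lambda\xi_1}u$. Then
\begin{equation}\label{w-eq}
w_t=\Delta w-F,\qquad F=(1-v)w,\qquad 0\le F\le w .
\end{equation}

\noindent{\bf Step 1.} We show that $F$ is concentrated near the hyperplane
$\xi_1=0$. Since $w(0,\cdot)$ has compact support, $w\le C\Gamma_{1+t}(\xi)$. In
particular, $u\le Ce^{-\lambda\xi_1}$. We also have
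\begin{equation}\label{depletion-eq}
(\p_t-D\Delta-c\p_{\xi_1}+\mu)(1-v)\le u .
\end{equation}
By \eqref{kappa-eq} and comparison in the half-space $\xi_1>0$, there is $C_1$
such that
\begin{equation}\label{v-rough-eq}
1-v\le C_1e^{-\kappa\xi_1}.
\end{equation}

Fix $t\ge1$. Let $\ell=L(t)+R_0$, where $B_{R_0}(0)$ contains the support of
$u_0$. By Lemma \ref{bound-lem}, $w\le Ce^{-\lambda L(t)/2}$ on
$[0,t]\times\{\xi_1\le-L(t)\}$. The Dirichlet heat kernel of $\{\xi_1>-\ell\}$
is at most $t^{-1}(\xi_1+\ell)(\eta_1+\ell)\Gamma_t(\xi-\eta)$. Comparison in
this half-space gives, for all $\xi$,
$$
w(t,\xi)\le CL(L+|\xi_1|)\,t^{-1}\Gamma_{1+t}(\xi)+Ce^{-\lambda L/2}.
$$
Let $\cG=(1+t)^{-b}e^{-|\xi|^2/(8(1+t))}$. Taking a geometric mean, we see that
$\min\{\Gamma_{1+t},e^{-\lambda L/2}\}\le C(1+t)^{-3}\cG$. Hence, for all
$t\ge0$,
\begin{equation}\label{w-upper-eq}
w\le CL(L+|\xi_1|)\,\cG\quad\text{on }\RR^N,\qquad
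w\le C(1+t)^{-3}\cG\quad\text{for }\xi_1\le-L .
\end{equation}
Using \eqref{v-rough-eq} for $\xi_1\ge L$, we obtain
\begin{equation}\label{F-eq}
F\le C\big(L^2\,{\bf 1}_{\{|\xi_1|\le L\}}+(1+t)^{-3}\big)\,\cG .
\end{equation}
It follows that
\begin{equation}\label{moment-eq}
\int_0^\infty\!\!\int|\xi_1|\,(1+t+|\xi|^2)^{1/3}F\,d\xi\,dt
\le C\int_0^\infty L^4(1+t)^{-7/6}dt<\infty .
\end{equation}

\noindent{\bf Step 2.} We study the limit in \eqref{shift-eq}. By \eqref{w-eq}
and \eqref{moment-eq},
$$
\alpha(\omega):=(4\pi)^{-N/2}\lim_{t\to\infty}\int\xi_1w\,d\xi
=(4\pi)^{-N/2}\Big(\int\xi_1w(0,\xi)\,d\xi
-\int_0^\infty\!\!\int\xi_1F\,d\xi\,dt\Big)
$$
exists uniformly in $\omega$. Hence $\alpha$ is continuous.

Let $j$ solve $j''=C_1e^{-\kappa z}j$ on $[0,\infty)$ with $j(0)=0$ and
$j'(0)=1$, and extend it by zero to $z<0$. By \eqref{gronwall-eq},
$z^+\le j(z)\le Cz^+$. In the sense of distributions,
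$j''\ge C_1e^{-\kappa z}j$ on $\RR$. Thus \eqref{w-eq} and \eqref{v-rough-eq}
show that $\int j(\xi_1)w\,d\xi$ is nondecreasing in $t$. It is positive at
$t=1$, so $\int\xi_1^+w\,d\xi\ge\delta$ for $t\ge1$. On the other hand,
$\int\xi_1^-w\,d\xi\to0$ by \eqref{w-upper-eq}. Therefore $\alpha>0$.

\smallskip
\noindent{\bf Step 3.} We prove (1). Let $\xi_1\ge0$ and
$\bar\xi=(-\xi_1,\xi')$. By Duhamel's formula,
\begin{equation}\label{odd-eq}
w(t,\xi)-w(t,\bar\xi)=\int K_t(\xi,\eta)w(0,\eta)\,d\eta
-\int_0^t\!\!\int K_{t-s}(\xi,\eta)F(s,\eta)\,d\eta\,ds,
\end{equation}
where
\begin{gather*}
K_\tau(\xi,\eta)=\Gamma_\tau(\xi-\eta)-\Gamma_\tau(\bar\xi-\eta)
=(4\pi)^{-N/2}\tau^{-b}\xi_1\eta_1\,\Theta,\\
\Theta=\exp\Big(-\frac{\xi_1^2+\eta_1^2+|\xi'-\eta'|^2}{4\tau}\Big)
\frac{\sinh a}{a},\qquad a=\frac{\xi_1\eta_1}{2\tau}.
\end{gather*}
Since $1\le a^{-1}\sinh a\le e^{|a|}$, we have $0<\Theta\le1$ and
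$1-\Theta\le C(|\xi|^2+|\eta|^2)/\tau$. Hence, for $0\le s\le t/2$,
$$
\big|t^bK_{t-s}(\xi,\eta)-(4\pi)^{-N/2}\xi_1\eta_1\big|
\le C\xi_1|\eta_1|\Big(\frac{s+|\xi|^2+|\eta|^2}{t}\Big)^{1/3}.
$$
By \eqref{moment-eq}, we also have
$\int_{t/2}^\infty\int|\eta_1|F\le Ct^{-1/3}$. So the initial term and the times
$s\le t/2$ contribute
$$
t^{-b}\Big(\alpha\xi_1+O\big(t^{-1/3}(1+|\xi|)^{5/3}\big)\Big)
$$
to the right side of \eqref{odd-eq}.

For the remaining times we use $\int|K_\tau|\,d\eta\le2$ and the Green function
of the half-line,
$$
\int_0^\infty\!\!\int_{\RR^{N-1}}|K_\tau(\xi,\eta)|\,d\eta'\,d\tau
=\min\{\xi_1,|\eta_1|\}.
$$
Together with \eqref{F-eq}, these show that the times $t/2\le s\le t$ contribute
$O(L^4t^{-b})$. Finally, $w\le CL^2t^{-b}$ on $\{\xi_1\le0\}$ by
\eqref{w-upper-eq}. We conclude that
$$
|t^bw(t,\xi)-\alpha\xi_1^+|\le CL^4\qquad\text{for }|\xi|\le2t^{1/5}.
$$
By the definition of $X$, we have $z=\xi_1+\lambda^{-1}\ln(t^b/\alpha)$ and
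$e^{\lambda z}u=t^bw/\alpha$. This proves (1).

\smallskip
\noindent{\bf Step 4.} We prove (2) and (3). The first bound in (2) follows from
\eqref{w-upper-eq}. For the second, fix $t$ and keep the relation
$z=\xi_1+\lambda^{-1}\ln(t^b/\alpha)$ for all times $s\in[t/2,t]$. For these
times and $z\ge0$, \eqref{w-upper-eq} gives $u\le CL^2e^{-\kappa z}$. By
\eqref{depletion-eq}, \eqref{v-rough-eq}, and comparison in $\{z>0\}$,
$$
1-v(s,\xi)\le CL^2e^{-\kappa z}+C_1e^{-\delta_0(s-t/2)}e^{-\kappa\xi_1}.
$$
Taking $s=t$ proves (2).

By (2), $v\ge\frac12$ on $\{z\ge L\}$ at time $t-1$. By (1), if $C_2$ is large,
then at time $t-1$ we have $u\ge e^{-CL^4}$ on each unit ball centered at a
point $y=(C_2L^4,y_0')$ with $|y_0'|\le\frac12t^{1/5}$. Now apply
\eqref{lower-eq}, with $M=C\ln(2+t)$ for $v$ and $M=\gamma$ for $u$. For $u$,
take $y_0'=y'$ if $|y|\le\frac12t^{1/5}$, and $y_0'=0$ in general. This gives
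(3).
\end{proof}

\section{Convergence to the minimal wave}

We now combine the last two sections and prove Theorems \ref{main-thm} and
\ref{wave-thm}(3). Let $S(t)=ct-\frac{N+2}{c}\ln t$, so that $X-S$ is bounded.
We first treat the front and the region ahead of it.

\begin{proposition}\label{front-prop}
For every $M>0$, the convergence in Theorem \ref{main-thm} holds uniformly for
$R\ge S(t)-M$ and $\omega\in\mathbb S^{N-1}$.
\end{proposition}

\begin{proof}
Fix $\omega$ and a large $t$, and let $T=t^{1/3}$ and $L=L(t)$. With
$z=y\cdot\omega$, the function
$$
(t',y)\longmapsto(u,v)\big(t+t',\,(X(t,\omega)+ct')\omega+y\big),
\qquad 0\le t'\le T,
$$
solves \eqref{moving-eq}. Note that
\begin{equation}\label{frame-eq}
X(t+t',\omega)-X(t,\omega)-ct'=O(t^{-2/3})\qquad(0\le t'\le T).
\end{equation}
We estimate $\cE$ at $t'=0$. We use Proposition \ref{edge-prop}, Lemma
\ref{bound-lem}, \eqref{psi-eq}, and the bounds
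$$
E_1\le u+CU\big(1+(\ln u)^-\big),\qquad E_2\le1+(\ln v)^- .
$$

Consider first $E_2$. If $z\ge0$ and $L^2e^{-\kappa z}$ is smaller than a
suitable constant, then $v,V\ge\frac12$ and
$E_2\le C(v-V)^2\le CL^4e^{-2\kappa z}$. For the other $z\ge0$, we have
$1\le CL^4e^{-2\kappa z}$. Thus $E_2\le CL^4e^{-2\kappa z}(L+z)^2$ for all
$z\ge0$. For $z\le0$, we have $E_2\le C(L+|z|)^2$. Since $2\kappa>\lambda$,
$$
\psi E_2\le\frac{CL^6}{1+|z|}\qquad\text{on }\RR^N .
$$

Next, let $|y|\le\frac12t^{1/5}$. If $z\ge C_3L^4$ with $C_3$ large, then
$|u/U-1|\le CL^4/z\le\frac12$, and so $\psi E_1\le CL^8/z$. If
$0\le z\le C_3L^4$, then $\psi E_1\le CL^{12}$. If $z\le0$, then
$\psi E_1\le Ce^{\lambda z/2}(L^4+|z|)^2$. In all three cases,
$\psi E_1\le CL^{16}/(1+|z|)$.

For arbitrary $y$, we have $\psi E_1\le CL^8(1+|y|)^3$. If
$|y|\ge\frac12t^{1/5}$, then $(1+|y|)^4\le C(|y|^2/T)^{12}$. Therefore
\eqref{initial-eq} holds with $\Lambda=CL^{16}$. By \eqref{frame-eq},
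Proposition \ref{edge-prop}(2),(3) at the times $t+t'$ shows in the same way
that $(1+|y|)^{-3}\cE$ is bounded on $[0,T]\times\RR^N$.

We may thus apply Proposition \ref{stability-prop}. By \eqref{H-eq} and
\eqref{psi-eq}, for each fixed $M'$ we obtain at $t'=T$
\begin{equation}\label{L2-eq}
\int_{|y|\le3L,\ z\ge-M'}
\Big((\sqrt u-\sqrt U)^2+(\sqrt v-\sqrt V)^2\Big)dy
\le C(M')\,L^{2m+17}t^{-1/12}.
\end{equation}
The right side tends to zero, and every large time has the form $t+t^{1/3}$.

Take any sequences $t_n\to\infty$, $\omega_n\in\mathbb S^{N-1}$, and $z_n$, with
$z_n$ bounded below and $z_n\le L(t_n)$. Put
$$
(u_n,v_n)(t,x)=(u,v)\big(t_n+t,\,(X(t_n,\omega_n)+z_n)\omega_n+x\big).
$$
By \eqref{frame-eq} and \eqref{L2-eq},
$$
(u_n,v_n)(t,x)-(U,V)(z_n+x\cdot\omega_n-ct)\to0
\qquad\text{in }L^1_{\rm loc}(\RR\times\RR^N).
$$
Since $u_n\ge0$ and $\p_tu_n\le\Delta u_n+u_n$, the local maximum principle for
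sub-solutions bounds $u_n$ on compact sets, uniformly in $n$. Interior parabolic
estimates then give local equicontinuity of $(u_n,v_n)$. Hence the convergence
holds at $(t,x)=(0,0)$. This proves the proposition for
$R\le X(t,\omega)+L(t)$. For larger $R$, both $(u,v)$ and the wave are uniformly
close to $(0,1)$, by Proposition \ref{edge-prop}(2).
\end{proof}

It remains to describe the solution behind the front. Let $(U_-,V_-)$ be the
limit of the wave under (H1), and let it stand for $(u^*,\gamma)$ under (H2) or
(H3). It suffices to prove
\begin{equation}\label{wake-eq}
\lim_{M\to\infty}\ \limsup_{t\to\infty}\ \sup_{|x|\le S(t)-M}
\big(|u-U_-|+|v-V_-|\big)=0 .
\end{equation}
Indeed, \eqref{wake-eq} and Proposition \ref{front-prop} imply first that
$(U,V)(-\infty)=(U_-,V_-)$, which gives Theorem \ref{wave-thm}(3), and then that
Theorem \ref{main-thm} holds.

\begin{proof}[Proof of \eqref{wake-eq} under (H1)]
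Let $\ep>0$ be small. By Proposition \ref{front-prop}, there are $M$ and $t_0$
such that $|u-U_-|+|v-V_-|\le\ep$ on the lateral boundary of
$$
\Omega=\{(t,x):\ t>t_0,\ |x|<S(t)-M\}.
$$
We increase $t_0$ when necessary, and assume $c/2\le S'\le c$ for $t\ge t_0$.

We will use the following observation. Suppose that
$h_t\le d\Delta h+Ce^{-\delta t}$ in $\Omega$, with $d>0$, and that $h\le0$ on
the lateral boundary. Then
\begin{equation}\label{observation-eq}
\limsup_{t\to\infty}\ \sup_{|x|\le S(t)-M}h\le0 .
\end{equation}
Indeed, after any time $t_1\ge t_0$, $h$ lies below
$C\delta^{-1}e^{-\delta t_1}$ plus a solution of the heat equation with
compactly supported data. Let $t\to\infty$ and then $t_1\to\infty$.

Put $\delta_1=(\gamma-V_-)/2$ if $\gamma>0$, and $\delta_1=\frac12$ if
$\gamma=0$. We may assume $\ep<\delta_1$. Let
$$
J=\exp\Big(\sqrt{1+\nu^2|x|^2}-\nu(S(t)-M)\Big).
$$
Then $J\le3$ in $\Omega$, $J\ge1$ on the lateral boundary, and
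$0\le\Delta J\le C\nu^2J$. We fix $\nu>0$ small, independently of $\ep$, so that
\begin{equation}\label{J-eq}
-\delta_1J\le J_t-d\Delta J\le-\lambda\nu J\qquad\text{for }d\in\{1,D\}.
\end{equation}

Suppose that $\gamma>0$. Applying \eqref{observation-eq} to $h=v-V_--\ep$, we
get the required upper bound for $v$. In particular, $v-\gamma\le-\delta_1$ in
$\Omega$ if $t_0$ is large. By \eqref{J-eq} and comparison,
$u\le\ep J+C_\ep e^{-\delta_1t}$ in $\Omega$. Consequently,
\eqref{observation-eq} applies to
$$
h=V_--\ep-v-\frac{\ep}{\lambda\nu}(3-J).
$$
Hence the upper limit in \eqref{wake-eq} is at most $C\ep$.

Suppose that $\gamma=0$. Applying \eqref{observation-eq} to $h=1-\ep-u$, we get
the required lower bound for $u$, and $u\ge\frac12$ in $\Omega$ if $t_0$ is
large. As before, $v\le\ep J+C_\ep e^{-\delta_1t}$ in $\Omega$. If
$4\ep\le\lambda\nu$, then
$$
(4-J)\exp\Big(C_\ep\int_0^te^{-\delta_1s}ds\Big)
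$$
is a bounded super-solution of the linear equation $h_t=\Delta h+vh$ in
$\Omega$, and it is at least $1$. Use this for one fixed $\ep$, and use
Proposition \ref{front-prop} outside $\Omega$. It follows that $u\le C_4$ on
$[0,\infty)\times\RR^N$ for some $C_4$. For every small $\ep$, we can now apply
\eqref{observation-eq} to
$$
h=u-1-\ep-\frac{C_4\ep}{\lambda\nu}(3-J).
$$
Again the upper limit in \eqref{wake-eq} is at most $C\ep$.
\end{proof}

\begin{proof}[Proof of \eqref{wake-eq} under (H2) or (H3)]
By Lemma \ref{bound-lem}, $u$ is bounded. Hence the translates of $(u,v)$ by
points $(t_n,x_n)$ with $t_n\to\infty$ converge locally uniformly, along a
subsequence, to a bounded entire solution. Fix a large $t_0$ and let
$\mathcal W=\{t\ge t_0,\ |x|\le S(t)\}$. By Proposition \ref{front-prop}, $u$
and $v$ have positive lower bounds on $\mathcal W\cap\{|x|\ge S(t)-M\}$ for each
$M$.

\smallskip
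\noindent{\bf Step 1.} We prove that $u$ and $v$ have positive lower bounds on
$\mathcal W$, by a persistence argument of the kind used in \cite{DGM}. If
$\mu>0$, the bound for $v$ follows from $v_t\ge D\Delta v+\mu-Cv$. In the
remaining cases, the function $h=v$ or $h=u$ solves $h_t=d\Delta h+ah$ with a
bounded coefficient $a$. Consider the following property.

\smallskip
\noindent(P) {\it There is $a_0>0$ such that, whenever $(t_n,x_n)\in\mathcal W$
and $h(t_n,x_n)\to0$, we have $a(t_n+\cdot,x_n+\cdot)\to a_0$ locally
uniformly.}
\smallskip

We first show that (P) implies $\inf_{\mathcal W}h>0$. Choose $R$ so that the
principal Dirichlet eigenvalue of $-d\Delta$ in $B_R$ is at most $a_0/4$. By
Harnack's inequality, there is $c_1\in(0,1)$ such that
$h(t+1,\cdot)\ge c_1h(t,x)$ on $B_R(x)$ for all $(t,x)\in\mathcal W$. Choose an
integer $n_0$ with $c_1e^{a_0(n_0-1)/4}\ge1$. By (P), there is $\delta>0$ such
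that $a\ge a_0/2$ on $[t,t+n_0]\times B_R(x)$ whenever $(t,x)\in\mathcal W$ and
$h(t,x)\le\delta$. In that case, comparison with the principal eigenfunction
gives $h(t+n_0,x)\ge h(t,x)$. Hence, for all $(t,x)\in\mathcal W$,
$$
h(t+n_0,x)\ge\min\{h(t,x),\,c_1^{n_0}\delta\}.
$$
Every point of $\mathcal W$ is reached, by time steps of length $n_0$, from a
point of $\mathcal W$ with $t\le t_0+n_0$ or $|x|\ge S(t)-cn_0$. At such points
$h$ has a positive lower bound. Thus $\inf_{\mathcal W}h>0$.

We now verify (P). For a sequence as in (P), we necessarily have
$S(t_n)-|x_n|\to\infty$. In any limit of translates, $h$ vanishes identically,
by the strong maximum principle and uniqueness. If $h=v$ and $\mu=0$, the limit
of $u$ is a bounded entire solution of $u_t=\Delta u-\gamma u$, and so it is
zero. Hence (P) holds with $a_0=\rho$. We therefore have $\inf_{\mathcal W}v>0$
in all cases. If $h=u$, the limit of $v$ is then an entire solution of
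$v_t=D\Delta v+(\mu+\rho v)(1-v)$ with $\inf v>0$ and $v\le1$. It equals $1$ by
comparison with the ODE. Hence (P) holds with $a_0=r$.

\smallskip
\noindent{\bf Step 2.} Let $(u,v)$ now denote any limit of translates with
$S(t_n)-|x_n|\to\infty$. By Step 1, it takes its values in a compact subset of
$(0,\infty)^2$. We must show that $(u,v)\equiv(u^*,\gamma)$.

Apply Lemma \ref{entropy-lem} to the constant solution $(u^*,\gamma)$, in the
original frame. Here $A=-\mu/\gamma$, and $E_1$, $E_2$ are comparable to
$(u-u^*)^2$, $(v-\gamma)^2$, respectively. Let
$Q=(v-\gamma)^2+|\nabla u|^2+|\nabla v|^2$. Since $\mu+\rho>0$, for $R\ge1$ we
have
$$
\frac d{dt}\int\zeta_R(E_1+E_2)
\le-\delta\int\zeta_RQ+\frac C{R^2}\int\zeta_R(E_1+E_2).
$$
The reaction terms for $u$ and $v$ are $O(|v-\gamma|)$ and
$-v(u-u^*)+O(|v-\gamma|)$, respectively. Integration by parts and Young's
inequality therefore give
$$
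\frac d{dt}\int\zeta_R(u-u^*)(v-\gamma)
\le-\delta\int\zeta_R(u-u^*)^2+C\int\zeta_RQ .
$$
Choose first $\ep$ small and then $R$ large. The quantity
$$
I(t)=\int\zeta_R\big(E_1+E_2+\ep(u-u^*)(v-\gamma)\big)
$$
is then comparable to $\int\zeta_R(E_1+E_2)$ and satisfies $I'\le-\delta I$.
Since $I$ is bounded on $\RR$, it vanishes identically. This proves
\eqref{wake-eq} and completes the proofs of Theorems \ref{wave-thm} and
\ref{main-thm}.
\end{proof}

\end{document}
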